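# Ergodic billiards with a random density have GOE level statistics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a compact surface, possibly with boundary and with jump discontinuities of the metric, whose ray-splitting billiard dynamics is ergodic. We multiply the area element by a random Hölder density equal to one outside an arbitrarily small disc. This changes neither the metric nor the classical dynamics. We prove that almost surely the eigenvalue spacings of the resulting Laplacian, measured in units of the local mean spacing, are distributed as in the Gaussian Orthogonal Ensemble. No hyperbolicity or rate of mixing is assumed.

## 1. Introduction

Chaotic motion of a classical particle is expected to leave two marks on the corresponding quantum system, one on its eigenfunctions and one on its eigenvalues. The first is the subject of the quantum ergodicity theorem of Shnirelman, Zelditch and Colin de Verdière: if the geodesic flow is ergodic, then almost all eigenfunctions equidistribute. This was extended to billiards in [GL, ZZ], and by Jakobson, Safarov and Strohmaier [JSS] to metrics with jumps, where rays split into reflected and refracted branches.

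Much less is known about the eigenvalues. On a surface $X$ the Weyl formula gives $\lambda_j\sim4\pi j/\mathrm{vol}\,X$. Let $(g_i)$ be the stationary sequence of consecutive spacings, normalised to mean one, in the bulk of a large matrix from the Gaussian Orthogonal Ensemble (GOE).

**Conjecture 1.1** (Bohigas–Giannoni–Schmit [BGS]). *For a generic chaotic system with time reversal symmetry, the normalised spacings $\lambda_{j+1}-\lambda_j$ have the same statistics as $(g_i)$.*

Genericity is needed because of symmetric and arithmetic examples [LS]. For ray-splitting billiards the conjecture has been studied in the physics literature, see e.g. [COA]. Rigorous results for chaotic Laplacians concern smoothed counting functions. The GOE variance was found for random surfaces of large genus in [Ru, Na]. Moy [Mo] obtained GOE fluctuations for random perturbations of Anosov systems depending on Planck's constant, in windows corresponding to logarithmic times. These results do not resolve individual spacings. Spacing statistics are known for discrete models such as long boxes [VV] and random regular graphs [OA1].

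The aim of this paper is to show that, in dimension two, the hypothesis of the quantum ergodicity theorem of [JSS] implies GOE spacings for almost every operator in a family with the same classical dynamics. The family consists of the weighted Laplacians
$$\Delta_w=-w^{-1}\mathrm{div}(w\nabla),\qquad w=e^{2\phi},$$
where $\phi$ is a Gaussian field supported in a small disc. The field does not depend on the frequency. Its amplitude can be arbitrarily small, and its Hölder exponent arbitrarily close to one. Our main result (Theorem 7.1) states that, for almost every $\phi$, the vectors
$$\mathbf r_j=\frac{(\lambda_{j+1}-\lambda_j,\dots,\lambda_{j+m}-\lambda_{j+m-1})}{\lambda_{j+m}-\lambda_j}\tag{1.1}$$
equidistribute according to the law of $\mathbf r=(g_1,\dots,g_m)/(g_1+\dots+g_m)$, for every $m$. It applies to negatively curved surfaces (including arithmetic ones), to Sinai billiards, to the stadium and, by [OA2], to triangles with an irrational angle.

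We do not prove the conjecture for $w=1$ or for smooth $w$: the roughness of $\phi$ is what mixes neighbouring levels. Nor do we show that the local mean spacing equals $4\pi/\mathrm{vol}\,X$.

The proof has two parts. In dimension two, the covariance of the matrix elements of $\phi$ is a convergent sum of tensor products of pseudodifferential operators. Quantum ergodicity therefore makes it close to the GOE covariance (Section 3). The error has no rate, and we have no local law for the density of states, so the usual methods of random matrix theory do not apply. Instead we prove a monotonicity inequality for the density of states by Gaussian integration by parts (Section 4). It shows that local limits of the spectrum exist (Section 5) and are Gibbs measures of the log-gas, which we then identify (Section 6).

The idea that a perturbation drives levels to the log-gas equilibrium goes back to Dyson and Pechukas. Quantum unique ergodicity was used to prove universality for band matrices in [BEYY]. The upper bound in Proposition 3.2 is a transversal bilinear estimate of the kind found in [BGT]. The Gibbs property of the sine processes is due to [DHLM]. Characterisations by loop equations or by the Gibbs property were obtained in [BH, As, CL], and [As] also compares with a circular ensemble. We give a direct proof of the version we need, using convexity in the spirit of [FS, EHL].

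## 2. Setting: surfaces with a random density

Let $X$ be a compact surface as in [JSS, Section 2]. Its boundary is piecewise smooth and Lipschitz, and the metric is smooth up to either side of a piecewise smooth curve $Y$. Both $\partial X$ and $Y$ may be empty. For a continuous $w>0$, the operator $\Delta_w\ge0$ in $L^2(w\,d\mathrm{vol})$ is defined by the form $\int|\nabla u|^2w\,d\mathrm{vol}$ on $H^1$ or $H^1_0$. We write $\Delta=\Delta_1$.

Fix a disc $\mathcal O$ with closure disjoint from $Y\cup\partial X$. Isothermal coordinates identify it with a disc in $\mathbb R^2/2\pi\mathbb Z^2$ with metric $\varrho|dx|^2$. We assume that $|\varrho-1|\le c_0$, where $c_0$ is a small absolute constant. This can be arranged by shrinking $\mathcal O$.

**Assumption 2.1.** Let $A$ be a classical pseudodifferential operator of order zero with kernel compactly supported in $\mathcal O\times\mathcal O$, and let $\bar A$ be the Liouville mean of its symbol. Then, for orthonormal eigenfunctions $\psi_j^0$ of $\Delta$,
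$$\inf_{T>0}\limsup_{n\to\infty}\frac1n\sum_{j\le n}\Bigl\|\frac1T\int_0^Te^{it\sqrt\Delta}(A-\bar A)e^{-it\sqrt\Delta}\psi^0_j\,dt\Bigr\|^2=0 .$$

This is established in the proof of [JSS, Theorem 8.1] when the dead-end, grazing and singular trajectories have measure zero and the diagonal dynamics is ergodic. If $Y=\varnothing$, these conditions reduce to ergodicity of the billiard flow.

Fix $0.99<\alpha<1$ and a real nonzero $\chi\in C_0^\infty(\mathcal O)$. Put
$$\phi=\chi^2\sum_{k\in\mathbb Z^2\setminus0}|k|^{-1-\alpha}\gamma_ke_k,\qquad e_k(x)=\cos(k\cdot x)+\sin(k\cdot x),\tag{2.1}$$
with independent standard Gaussians $\gamma_k$. Almost surely $\phi$ is Hölder of every order less than $\alpha$.

We treat the spectrum in blocks. Fix $0<\tau\le c_0$, let $n_*\to\infty$ through the powers of $1+\tau$, and put
$$J=\{j:n_*\le j<(1+\tau)n_*\},\quad \lambda^2=\frac{4\pi n_*}{\mathrm{vol}\,X},\quad \kappa=\frac{1-\alpha}4,\quad s=\lambda^{2-2\alpha}=\lambda^{8\kappa}.$$
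Let $\mathcal I_i=\{E:|E/\lambda^2-1|\le ic_0\}$, and let $\phi_\lambda$ be the part of (2.1) with $|k|\le\lambda^3$. The Laplacian with weight $e^{2\phi_\lambda}$ is unitarily equivalent to
$$H=\Delta+V,\qquad V=-\Delta\phi_\lambda+|\nabla\phi_\lambda|^2 .$$
Outside the statement of Theorem 7.1, $\lambda_a$ and $\psi_a$ now denote the eigenvalues and real orthonormal eigenfunctions of $H$, and $A_{ab}$ are matrix elements in this basis.

Take a smooth radial $\beta_0\not\equiv0$, $0\le\beta_0\le1$, supported in $\{1\le|\xi|\le3/2\}$. Write
$$\gamma_k=\beta_0(k/\lambda)\,\omega_k+(1-\beta_0(k/\lambda)^2)^{1/2}\omega_k'$$
with independent standard Gaussians, whose law and expectation we denote by $\mathsf P$ and $\mathsf E$. We differentiate only in $\omega$, and write $\partial=(\partial_k)$ for this gradient. With $f_k=\partial_k\phi_\lambda$, put
$$V_k=\partial_kH=-\Delta f_k+2\langle\nabla\phi_\lambda,\nabla f_k\rangle,\qquad V_{kl}=\partial_k\partial_lH=2\langle\nabla f_k,\nabla f_l\rangle ,$$
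$$V(v)=\sum_kv_kV_k,\quad \mathcal S(B)=\sum_kV_kBV_k,\quad \mathcal C_{ab,cd}=\sum_k(V_k)_{ab}(V_k)_{cd},\quad S_{ab}=\mathcal C_{ab,ab}.$$
The Hilbert–Schmidt norm is $\|\cdot\|_2$. Finally, $\zeta$ is the piecewise linear function equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$.

## 3. Matrix elements of the perturbation

The following lemma is proved in Appendix A.

**Lemma 3.1.** *There is a seminorm $\|\cdot\|_*$ of $(\omega,\omega')$ with $\mathsf E\|\cdot\|_*\le\lambda^{-c}$ such that the following hold uniformly on $\Omega=\{\|\cdot\|_*\le1\}$.*

(a) *$|\nabla\phi_\lambda|$ and $|\nabla\sum\omega_kf_k|$ are at most $\lambda^{0.04}$.*

(b) *$\#\{\lambda_a\le E\}$ equals $E\,\mathrm{vol}X/4\pi+O(\lambda^{1.6})$ for $0\le E\le2\lambda^2$, and is $O(E)$ for larger $E$.*

(c) *$\sum_{|\lambda_a-E|\le y}\psi_a(x)^2\le Cy$ for $x\in\operatorname{supp}\chi$, $E\in\mathcal I_4$, $y\ge\lambda$.*

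(d) *$\|\mathbf 1(|\Delta-E|\ge ry)\,\mathbf 1(|H-E|\le y)\|\le C\lambda^{2/3}y^{-1}r^{-1/2}$ for $E\in\mathcal I_4$, $\lambda^{0.9}\le y\le\lambda$, $r\ge4$.*

From now on we work on $\Omega$. By (a), the function $V(v)$ has $L^2$ norm at most $C\sqrt s|v|$. By duality,
$$\mathcal S(B)\le Cs\,B(x,x)\mathbf 1_{\operatorname{supp}\chi}\quad(B\ge0),\qquad\text{and also}\qquad \mathcal S(I)\le Cs\lambda^2\mathbf 1_{\operatorname{supp}\chi},\tag{3.1}$$
where the right hand sides are multiplication operators.

A *test operator* is a semiclassical pseudodifferential operator with parameter $1/\lambda$, with kernel compactly supported in $\mathcal O\times\mathcal O$ and a fixed compactly supported principal symbol. We denote by $\bar A(E)$ the Liouville mean of the symbol over $\{|\xi|_g^2=E/\lambda^2\}$. Let $P_E=\mathbf 1(|H-E|\le\lambda)$. We identify Hilbert–Schmidt operators with their kernels. The next result is proved in Appendix B.

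**Proposition 3.2.** *Let $E,E'\in\mathcal I_3$.*

(i) *$\|P_EV(v)P_{E'}\|_2\le C\sqrt s|v|$.*

(ii) *There is a positive continuous function $\mathfrak c$ with the following property. For each $\varepsilon>0$ there are finitely many test operators $A_\nu,B_\nu$ such that, for large $\lambda$ and all $Z=Z^{T}=P_EZP_E$,*
$$\Bigl|\sum_k|\mathrm{Tr}\,V_kZ|^2-s\sum_\nu\langle(A_\nu\otimes B_\nu)Z,Z\rangle\Bigr|\le\varepsilon s\|Z\|_2^2 .$$
*Moreover, $|\sum\bar A_\nu(E)\bar B_\nu(E)-2\mathfrak c(E/\lambda^2)|\le\varepsilon$ and $\sum\|P_EA_\nu P_E\|\,\|P_EB_\nu P_E\|\le C$, with $C$ independent of $\varepsilon$.*

Ergodicity enters only through the following lemma.

**Lemma 3.3.** *For a test operator $A$ and $\lambda_a\in\mathcal I_3$ let*
$$e_a(A)=\sum_{b:\,|\lambda_b-\lambda_a|\le\lambda^{0.9}}|A_{ab}-\bar A(\lambda_a)\delta_{ab}|^2 .$$
*Then $\sum_ae_a(A)=o(\lambda^2)$ uniformly on $\Omega$.*

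*Proof.* Consider $\Delta$ first. Averaging over time $T$ multiplies the matrix elements between eigenvalues at distance $O(\lambda^{0.9})$ by $1+o(1)$. So Assumption 2.1 gives the statement for classical operators, with any multiple of $\lambda^{0.9}$. On a spectral interval of length $\varepsilon\lambda^2$, a test operator differs from a classical one by $O(\varepsilon)+o(1)$ in norm. This gives the statement for test operators.

Now let $P=\mathbf 1(|H-E|\le2\lambda^{0.9})$ and $P'=\mathbf 1(|\Delta-E|\le8\lambda^{0.9})$. By Lemma 3.1(d),
$$\|P(A-\bar A(E))P\|_2\le\|P'(A-\bar A(E))P'\|_2+o(\|P\|_2).$$
It remains to square and sum over $E\in\lambda^{0.9}\mathbb Z$. ∎

To obtain an almost sure result we shall need to tilt the Gaussian measure. Let $\theta=\theta_\lambda\ge0$ be any Lipschitz functions supported in $\Omega$ with
$$\mathsf E\,\theta^2=1,\qquad \mathsf E|\partial\theta|^2\le s\lambda^{-3\kappa}.\tag{3.2}$$
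We write $\mathbf P$ and $\mathbf E$ for probability and expectation when $(\omega,\omega')$ has law $\theta^2d\mathsf P$ and $j$ is uniform in $J$. Put $s_j=s\,\mathfrak c(j/n_*)\asymp s$.

By Lemma 3.1(b), $\mathbf E|\lambda_{j+i}-\lambda_j|\le C|i|$ for fixed $i$. Hence Proposition 3.2 and Lemma 3.3 give
$$s_j^{-1}\mathcal C_{ab,cd}\to\delta_{ac}\delta_{bd}+\delta_{ad}\delta_{bc}\tag{3.3}$$
boundedly in probability, for $a,b,c,d$ at fixed distances from $j$.

The eigenvalues are locally Lipschitz in $\omega$, and their gradients agree almost everywhere on the set where they coincide. So $\partial_k\lambda_a=(V_k)_{aa}$ almost everywhere, and $|\partial\lambda_a|\le C\sqrt s$ in $\mathcal I_3$. By (3.3), $\mathbf P(\lambda_{j+1}=\lambda_j)\to0$.

## 4. A monotonicity inequality

### 4.1. Resolvent estimates

For $z=E+i\eta$ with $\eta>0$ write $G=(H-z)^{-1}=R+iF$ and $h=|G|$. Put
$$\mu=\mathrm{Tr}\,F,\quad N=\eta\mu,\quad \sigma=\eta\,\frac{\partial\log N}{\partial\eta}\in[0,2],\quad \Gamma=\mathcal S(F),\quad \mathcal M=s^2\mu^2\|G\|_2^2=\frac{s^2N^3}{\eta^4}.$$
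Thus $N$ is a smoothed number of eigenvalues, and $\sigma=1$ corresponds to a flat density of states. We have $\mathrm{Re}\,\mathrm{Tr}\,G^2=(\sigma-1)\|G\|_2^2$.

We call $z$ *admissible* if
$$E\in\mathcal I_2,\qquad N\ge1,\qquad \eta\le\min(\lambda^{2/3},\,2\lambda^\kappa N^{1/2+\kappa}).$$
By Lemma 3.1(b), we then have $N\le C\lambda^2$ and
$$\|G\|_2^2=N\eta^{-2}\ge c\lambda^{-6\kappa}\ge\lambda^{-0.02},\qquad\sum_{|\lambda_a-E|\ge y}h_a^2\le C\lambda^{1.6}y^{-2}\quad(y\le\lambda).\tag{4.1}$$

**Lemma 4.1.** *Let $z$ be admissible and $G_1,\dots,G_4\in\{G,G^*\}$. Then*
$$\|h^{1/2}V(v)h^{1/2}\|_2\le C\sqrt s\,|v|/\eta,\qquad \mathrm{Tr}\,F\Gamma\le Cs\mu^2,\qquad\|h^{1/2}\Gamma h^{1/2}\|_2^2\le C\mathcal M,\tag{4.2}$$
$$\Bigl|\sum_{k,l}\mathrm{Tr}\,V_kG_1V_lG_2V_kG_3V_lG_4\Bigr|+\Bigl|\sum_{k,l}\mathrm{Tr}\,V_{kl}G_1V_lG_2V_kG_3\Bigr|\le C\mathcal M/N.\tag{4.3}$$

*Proof.* Let $\Pi_r=\mathbf 1(|H-E|\le r\lambda)$, $q=\lambda|H-E-i\lambda|^{-1}$ and $t=q^2+\lambda^{-1/3}q$. For $r\ge r'\ge1$,
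$$\|\Pi_rV(v)\Pi_{r'}\|_2^2\le Cs|v|^2\,r'\min(r,\lambda).$$
This follows from Proposition 3.2(i) if $r\le c_0\lambda/2$, and from Lemma 3.1(c) otherwise. Summing over dyadic $r,r'$, we obtain
$$\|t^{1/2}V(v)t^{1/2}\|_2^2\le Cs|v|^2.\tag{4.4}$$
Since $h\le Ct/\eta$, the first estimate in (4.2) follows.

For functions $u,u'$ of $H$ put $[u,u']=\sum u_au'_bS_{ab}$. Let $h_0=h\Pi_1$, $h_1=h-h_0$ and $\tilde q=\lambda^{-5/3}q^{2/3}$. By Lemma 3.1(c), $\sum q_a^{4/3}\psi_a(x)^2\le C\lambda$ on $\operatorname{supp}\chi$. By (3.1), $\|\mathcal S(\Pi_r)\|\le Cs\lambda\min(r,\lambda)$. Together with (4.4) these bounds give
$$[h_0^2,h_0^2]\le Cs\|G\|_2^4,\qquad[h_0^2,\tilde q]\le Cs\lambda^{-1/3}\|G\|_2^2,\qquad[\tilde q,\tilde q]\le[\tilde q^2,1]\le Cs\lambda^{-1/3}.$$
By (4.1), the last two quantities are at most $s\lambda^{-1/4}\|G\|_2^4$. Each of $h^2$, $h^2/t$, $h^2q^{-4/3}$ and $h/\lambda$ is bounded by $C(h_0^2+\tilde q)$. So the bracket of any two of them is at most $Cs\|G\|_2^4$. In particular, $\mathrm{Tr}\,F\Gamma=\eta^2[h^2,h^2]\le Cs\mu^2$.

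By (3.1), $\|\mathcal S(\eta h_1^2)\|\le Cs\eta/\lambda=o(s\mu)$. Applying (4.4) to $\mathcal S(\eta h_0^2)$, we get $\|t^{1/2}\Gamma t^{1/2}\|\le Cs\mu$. Since $2h_ah_b\le h_a^2t_b/t_a+h_b^2t_a/t_b$ and $\Gamma\ge0$,
$$\|h^{1/2}\Gamma h^{1/2}\|_2^2\le\mathrm{Tr}(h^2t^{-1}\Gamma t\Gamma)\le Cs\mu\,\eta\,[h^2/t,h^2]\le C\mathcal M.\tag{4.5}$$

The first sum in (4.3) is bounded by $\sum h_ah_bh_ch_d|\mathcal C_{da,bc}\,\mathcal C_{ab,cd}|$. Put $h'=h/t$ and use $2h'_ah'_c\le h_a'^2+h_c'^2$. The Cauchy–Schwarz inequality and (4.4) bound the sum by
$$\sum_{a,b,c,d}t_at_bt_ct_d\,h_a'^2h_b'^2\,\mathcal C_{ab,cd}^2\le Cs\,[h^2/t,h^2/t]\le Cs^2\|G\|_2^4=C\mathcal M/N .$$

For the second sum put $f^{bc}=\sum_l(V_l)_{bc}f_l$, so that $\|\nabla f^{bc}\|_{L^2}^2\le Cs\lambda^{-2}S_{bc}$. This sum is bounded by
$$2\sum_{b,c,d}h_bh_ch_d\int|\nabla f^{bc}||\nabla f^{cd}||\psi_b\psi_d|\le2\sum_{b,c}h_ch_b^2q_b^{-4/3}\int|\nabla f^{bc}|^2\sum_dq_d^{4/3}\psi_d^2 .$$
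The right hand side is at most $Cs\,[h/\lambda,h^2q^{-4/3}]\le C\mathcal M/N$. ∎

Below, $\varepsilon_j$ denotes nonnegative functions of $(j,\omega,\omega')$ that do not depend on $z$ and satisfy $\mathbf E\,\varepsilon_j\to0$.

**Lemma 4.2.** *Fix $K$. For admissible $z$ with $|E-\lambda_j|\le K\eta$,*
$$|\mathrm{Tr}\,\Gamma G\Gamma G-s_j^2\mu^2\,\mathrm{Tr}\,G^2|\le(C/N+\varepsilon_j)\mathcal M ,$$
*where $C$ does not depend on $K$. Moreover, $\mathbf P\bigl(N(\lambda_j+i\lambda^{2/3})>C\lambda\bigr)\to0$.*

*Proof.* By (4.2), it suffices to bound $\|h^{1/2}(\Gamma-s_j\mu)h^{1/2}\|_2$ by $(C/N+\varepsilon_j)\mathcal M^{1/2}$.

Since $h_1^2/t\le C\tilde q$, estimate (4.5) gains a factor $\lambda^{-1/4}$ when both factors $h$ are replaced by $h_1$. As $\Gamma\ge0$, the mixed term is then $o(\mathcal M)$ as well. In view of (4.1), we may therefore replace $h$ by $h_0$ and $F$ by $F_0=\eta h_0^2$.

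Apply Proposition 3.2(ii), after polarisation, to symmetrised products of eigenfunctions. On the range of $P_E$ it gives
$$\mathcal S(F_0)=\frac s4\sum_\nu\bigl(A_\nu\mathrm{Tr}(B_\nu F_0)+B_\nu\mathrm{Tr}(A_\nu F_0)+A_\nu F_0B_\nu+B_\nu F_0A_\nu\bigr)+O(\varepsilon s\mu)$$
in operator norm. The last two terms in the sum contribute $O(s/\eta)=O(s\mu/N)$.

Let $e_a$ be the sum of the quantities in Lemma 3.3 for the $A_\nu$, $B_\nu$ and their adjoints. Let $e_j^*$ be its Hardy–Littlewood maximal function on $\mathbb Z$. The $e_a$ are bounded, so $\mathbf E\,e_j^*\to0$. Up to a factor depending on $K$, the sequence $h_a^2$ decreases away from $j$. Hence $\sum h_a^2e_a\le C_Ke_j^*\|G\|_2^2$.

For each of our test operators $A$ this gives $|\mathrm{Tr}\,AF_0-\bar A(E)\mu|\le\varepsilon_j\mu$. It also gives $\|h_0^{1/2}(A-\bar A(E))h_0^{1/2}\|_2\le\varepsilon_j\|G\|_2$: use $2h_ah_b\le h_a^2+h_b^2$ when both eigenvalues are within $\lambda^{0.9}/2$ of $E$, and (4.1) otherwise. Letting $\varepsilon\to0$ slowly proves the first claim.

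For the second, apply Lemma 3.3 to a test operator with positive mean supported over $\operatorname{supp}\chi$. With Lemma 3.1(c) this gives $\mathrm{Tr}\,P_{\lambda_j}\le C\lambda+Ce_j^*\,\mathrm{Tr}\,P_{\lambda_j}$. The remaining eigenvalues contribute $O(\lambda)$ to $N$ by (4.1). ∎

### 4.2. Integration by parts

We now let $z$ depend on $\omega$, with $|\partial z|\le C\sqrt s$. For a function $\varphi$ of $\omega$ write $\dot\varphi=\eta|\partial\varphi|/\sqrt s$. At fixed $z$, (4.2) gives $|\partial\,\mathrm{Tr}f(H)|\le C\sqrt s\,\eta^{-1}\|f'(H)/h\|_2$. Apply this to $N=\sum\eta^2h_a^2$ and $\sigma N=2\sum\eta^2(\lambda_a-E)^2h_a^4$, and estimate the $z$-derivatives by Cauchy–Schwarz. We obtain
$$\dot N\le C\sqrt\sigma\,N,\qquad\dot\sigma\le C.\tag{4.6}$$

Put
$$W=\sum_k(\omega_kV_k-V_{kk})+2\mathcal S(R),\qquad\mathcal E=\mathcal M^{-1}\,\mathrm{Tr}\,WFWF\ \ge0 .$$

**Proposition 4.3.** *Let $z$ and $\varphi\ge0$ depend on $(j,\omega,\omega')$ and be locally Lipschitz in $\omega$. Suppose that, where $\varphi\theta\neq0$, the point $z$ is admissible, $\eta$ is bounded away from zero for each $\lambda$, $|E-\lambda_j|\le K\eta$ and $|\partial z|\le C\sqrt s$. Then*
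$$\mathbf E\,\varphi^2\Bigl(\frac{\mathcal E}2+\frac{2s_j^2}{s^2}(1-\sigma)\Bigr)\le C\,\mathbf E\bigl(\varphi^2(N^{-1}+\varepsilon_j)+N^{-2}\dot\varphi^2\bigr).\tag{4.7}$$

*Proof.* For a family $U=(U_k)$ let $\delta U=\sum_k(\omega_k-\partial_k)U_k$. First fix $z$. From $\partial_kG=-GV_kG$ we get
$$\delta(FV_kF)=FWF+R\Gamma F+F\Gamma R,\qquad\delta(GV_kG)=G(W+2i\Gamma)G .$$
Consider
$$\Psi_k=\mathrm{Tr}\,WFV_kF-\mathrm{Im}\,\mathrm{Tr}\,\Gamma GV_kG .$$
Since $\mathrm{Im}(G\Gamma G)=R\Gamma F+F\Gamma R$, the terms containing both $W$ and $\Gamma$ cancel:
$$\delta\Psi=\mathrm{Tr}\,WFWF-2\,\mathrm{Re}\,\mathrm{Tr}\,\Gamma G\Gamma G-\sum_k\mathrm{Tr}(\partial_kW)FV_kF+\mathrm{Im}\sum_k\mathrm{Tr}(\partial_k\Gamma)GV_kG .$$

The derivatives of $\mathcal S(R)$ and $\Gamma$ produce only sums of the two types in (4.3). The rest of $\partial_kW$ is $V_k+V_k'$, where $V'_k=2\langle\nabla\sum_l\omega_lf_l,\nabla f_k\rangle$. By Lemma 3.1(a),(c) and the argument for (3.1), $\|\sum V_k'FV_k'\|\le Cs/\eta\le Cs\mu$. So, by Cauchy–Schwarz, (4.2) and (4.1), these terms contribute $O(s\mu^2)=O(\lambda^{-2\kappa}\mathcal M)$. Lemma 4.2 now gives
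$$\mathcal M^{-1}\delta\Psi=\mathcal E+2(s_j/s)^2(1-\sigma)+O(N^{-1}+\varepsilon_j).$$

The $z$-derivatives of $R$ and $F$ lie between $\pm F/\eta$. Therefore (4.2) implies
$$\mathcal M^{-1}\bigl(|\Psi|+\eta|\nabla_z\Psi|\bigr)\le C\eta\,s^{-1/2}N^{-3/2}(1+\mathcal E)^{1/2}.$$
Now let $z$ vary and use $\mathsf E\,\delta(\theta^2\varphi^2\mathcal M^{-1}\Psi)=0$. By (4.6), the derivatives of $z$, $\mathcal M$, $\varphi$ and $\theta$ contribute at most
$$C\,\mathbf E\,\varphi\,(\varphi+\dot\varphi+\varphi\dot\theta/\theta)\,N^{-3/2}(1+\mathcal E)^{1/2}.$$
Admissibility and (3.2) give $N^{-2}(\dot\theta/\theta)^2\le4\lambda^{2\kappa}|\partial\theta|^2/(s\theta^2)=\varepsilon_j$. Young's inequality yields (4.7). ∎

## 5. Local limits of the spectrum

### 5.1. Comparison of scales

Write $N_j(\eta)$ and $\sigma_j(\eta)$ for the values at $\lambda_j+i\eta$. For $n\ge2$ define $\eta_j(n)$ by $N_j(\eta_j(n))=n$, and let $\ell_j(n)=\pi\eta_j(n)/n$ be the local mean spacing. These are well defined with probability tending to one, and
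$$\eta_j(n)\le\lambda_{j+2n}-\lambda_j.\tag{5.1}$$
Let $\eta_j^*$ be the smaller of $\lambda^{2/3}$ and the first solution of $\eta=\lambda^\kappa N_j(\eta)^{1/2+\kappa}$. Note that $\eta_j^*\ge\lambda^\kappa$.

**Lemma 5.1.** *For every $D$ and all large $n$,*
$$\limsup_{\lambda\to\infty}\mathbf P\bigl(\sigma_j(\eta)<1-2n^{-3/5}\text{ for some }\eta\in[\eta_j(n),\eta^*_j]\bigr)\le C_Dn^{-D}.$$

*Proof.* Let $\epsilon=n^{-3/5}$ and $p\ge\max(2,5D)$. For $z=\lambda_j+i\eta$ with $\eta\le\lambda^{2/3}$ put
$$\varphi_0=\zeta\Bigl(\frac{1-\sigma}\epsilon\Bigr)\zeta\Bigl(\frac{2N}n\Bigr)\zeta\Bigl(\frac{\lambda^\kappa N^{1/2+\kappa}}\eta\Bigr),\qquad \mathcal D(\eta)=\int_\eta^{\lambda^{2/3}}\varphi_0^{2p}(1-\sigma)\frac{d\eta'}{\eta'} .$$
By (4.6), $\dot\varphi_0\le C\sqrt\sigma/\epsilon$ and $\dot{\mathcal D}\le C_p$. Apply (4.7) with $\varphi=\varphi_0^pe^{-\mathcal D/2}$. Where $\varphi_0>0$ we have $1-\sigma\ge\epsilon/2$ and $N^{-2}\epsilon^{-3}\le CN^{-1/5}$. Young's inequality lets us absorb a small multiple of $\epsilon\varphi^2$ on the left, and gives
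$$\mathbf E\,\varphi^2(1-\sigma)\le C_p\,\mathbf E\bigl(\varphi^2\varepsilon_j+\sigma N^{-p/5}\mathbf 1_{N\ge n/4}\bigr).$$

Integrate against $d\eta/\eta$. We have $\sigma\,d\eta/\eta=dN/N$ and $\int\varphi^2(1-\sigma)\,d\eta/\eta=1-e^{-\mathcal D(0)}$. In particular $\int\varphi^2d\eta/\eta\le2/\epsilon$. Thus
$$\mathbf E(1-e^{-\mathcal D(0)})\le C_pn^{-p/5}+o(1).$$
Finally, $\sigma_j$ and $\log N_j$ are uniformly Lipschitz in $\log\eta$. So $\mathcal D(0)\ge c\epsilon^2$ on the event in question. Increasing $p$ completes the proof. ∎

Off this event, $\mu=N_j/\eta$ is almost increasing up to $\eta_j^*$. By Lemma 4.2, its value there is $\lambda^{-\kappa}N^{1/2-\kappa}\le C\lambda^{1/2-2\kappa}$ with probability tending to one. Consequently
$$\lim_{n\to\infty}\limsup_{\lambda\to\infty}\mathbf P\bigl(\ell_j(n)<\lambda^{-1/2+1.9\kappa}\bigr)=0.\tag{5.2}$$

The opposite comparison of scales follows by counting.

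**Lemma 5.2.** *Let $2\le n\le M$. Let $\mathcal G$ be the set of $j\in J$ such that $0<\eta_j(n)\le\eta_j(M)\le\lambda^{\kappa/2}$ and $\sigma_j\ge\frac12$ on $[\eta_j(n),\lambda^\kappa]$. Then $\sum_{j\in\mathcal G}\ell_j(n)/\ell_j(M)\le C|J|$.*

*Proof.* Put $r_{ja}^2=(\lambda_a-\lambda_j)^2+\eta_j(M)^2$. The sum equals
$$\sum_a\sum_{j\in\mathcal G}\frac{\eta_j(n)}n\,\frac{\eta_j(M)}{r_{ja}^2}.$$
The terms with $\lambda_a>2\lambda^2$ contribute $O(\lambda^\kappa)$. So it suffices to bound the inner sum by a constant for each $a$.

By (5.1), the intervals $[\lambda_j,\lambda_j+\eta_j(n))$ overlap at most $2n$ times. Hence
$$\sum_{j:\,r_{ja}\le r}\eta_j(n)\le6nr.\tag{5.3}$$
A dyadic summation disposes of the terms with $r_{ja}>\lambda^\kappa$.

Divide the other $j$ into the classes $2^kM\le N_j(r_{ja})<2^{k+1}M$, $k\ge0$. Since $\sigma_j\le2$, in class $k$ we have $\eta_j(M)\le2^{-k/2}r_{ja}$. If $j,j'$ are in the same class and $r_{ja}\le r_{j'a}$, then Harnack's inequality gives
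$$N_j(r_{j'a})\le CN_{j'}(r_{j'a})\le CN_j(r_{ja}).$$
Since $\sigma_j\ge\frac12$, this forces $r_{j'a}\le Cr_{ja}$. By (5.3), class $k$ contributes $O(2^{-k/2})$. ∎

### 5.2. The limiting sequence

Consider the gaps $\lambda_{j+i+1}-\lambda_{j+i}$ and the lengths $\ell_{j+i}(n)$, for $i\in\mathbb Z$ and $n\ge2$. After passing to a subsequence, all their ratios (with values in $[0,\infty]$) and the indicators of the events in Lemma 5.1 converge jointly in law. The limit is invariant under shifts of $i$. By Skorokhod's theorem we may treat the convergence as almost sure.

By Lemma 5.1 and Borel–Cantelli, for all large dyadic $n$ the limiting ratios satisfy $\ell_j(M')/\ell_j(M)\le1+Cn^{-3/5}$ whenever $n\le M\le M'\le2n$. So, for such $n$, the limiting ratio $\ell_j(M)/\ell_j(n)$ converges as $M\to\infty$. Its limit is positive by Lemma 5.2 and Fatou's lemma. We can therefore choose a unit of length, depending on $\lambda$ and on the sample, in which $\lim_M\lim_\lambda\ell_j(M)=1$. In this unit let
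$$x_i=\lim(\lambda_{j+i}-\lambda_j)\in[-\infty,\infty].$$
We write $\mathbb P$ and $\mathbb E$ for the limiting probability and expectation.

At most $2M$ eigenvalues lie within $\eta_j(M)$ of $\lambda_j$. The sum of $(\lambda_a-\lambda_j)^{-2}$ over the others is at most $2M/\eta_j(M)^2=O(1/M)$. Hence $N$ and $\sigma$ converge to the same functions $N(z)$, $\sigma(z)$ formed from $(x_i)$, and $\mu(i\eta)\to\pi$ as $\eta\to\infty$.

All the $x_i$ are finite. Indeed, suppose that $x_k<\infty=x_{k+1}$. Infinitely many $x_i$ are finite, so all $x_i$ with $i\le k$ are. For these $i$ and large $n$, the limit of $\ell_{j+i}(n)$ is finite and positive. Thus $k$ is the least $i$ such that $(\lambda_{j+i+1}-\lambda_{j+i})/\ell_{j+i}(n)\to\infty$ for all $n$. But a stationary random subset of $\mathbb Z$ almost surely has no least element. The value $-\infty$ is excluded in the same way.

It follows that $j$ and $j+1$ define the same unit, so $(x_i)$ has stationary increments. The ergodic theorem and $\mu(i\eta)\to\pi$ give $x_k/k\to1$ and $\mathbb Ex_k=k$. By (5.1) and Lemma 5.1,
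$$\mathbb P(|x_k|\le|k|/20)\le C_D|k|^{-D}\quad\text{for every }D.\tag{5.4}$$

**Lemma 5.3.** $\mathbb E|x_k-k|\le C|k|^{0.41}$.

*Proof.* Fix $z$ in the upper half-plane and $M\ge|z|$, and put $L=\lambda_{j+M}-\lambda_j$. Apply (4.7) at the point $\lambda_j+zL/M$ with
$$\varphi=\zeta(n^{3/5}(1-\sigma))\,\zeta(N/n)\,\zeta(\lambda L)\,\zeta(\lambda^\kappa/L),\qquad\dot\varphi\le Cn^{3/5}.$$
Let $\lambda\to\infty$ and then $M\to\infty$. By (5.2) the last two factors disappear. Uniformly in $z$ we obtain
$$\mathbb E\,\mathbf 1_{N(z)\ge n}(1-\sigma(z))_+\le Cn^{-3/5}.$$

Let $\mathbb E'$ refer to the translation invariant point process of intensity one whose Palm version is $(x_i)$. Since $y\frac{d}{dy}\mu(iy)=(\sigma-1)\mu$,
$$(\mu(i\eta)-\pi)_+\le\int_\eta^\infty\bigl(\mu\,\mathbf 1_{\mu\ge\pi}(1-\sigma)_+\bigr)(iy)\,\frac{dy}y .$$
Write the factor $\mu$ as a sum over the points and use Campbell's formula. The $\mathbb E'$-expectation of the bracket is
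$$\int\frac{y\,dt}{t^2+y^2}\,\mathbb E\bigl(\mathbf 1_{\mu\ge\pi}(1-\sigma)_+\bigr)(t+iy)\le Cy^{-3/5}.$$
As $\mathbb E'\mu=\pi$, it follows that $\mathbb E'|\mu(t+i\eta)-\pi|\le C\eta^{-3/5}$ for $\eta\ge1$.

Let $\nu$ be the counting measure minus Lebesgue measure, and let $L\ge1$. The Littlewood–Paley decomposition writes
$$\mathbf 1_{[0,L]}=u_0+\sum_\eta\mathcal P_\eta*u_\eta,\qquad\|u_0\|_{L^1}\le C,\quad\|u_\eta\|_{L^1}\le C\eta,$$
where $\mathcal P_\eta$ is the Poisson kernel and $\eta\in[1,2L]$ is dyadic. Therefore $\mathbb E'|\nu[0,L]|\le CL^{2/5}$.

By (5.4), the number of points in $[0,1]$ has all moments. Summing over these points and using Hölder's inequality, we get $\mathbb E|\nu[0,L]|\le CL^{0.405}$. Hence $\mathbb P(x_k<k-t)\le Ck^{0.405}/t$ for $0<t\le k$. Integrate in $t$ and use $\mathbb Ex_k=k$. ∎

## 6. Identification of the limit

### 6.1. The Gibbs property

By Lemma 5.3 and (5.4), the principal value
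$$b_a(x)=\lim_{M\to\infty}\sum_{0<|i-a|\le M}\frac1{x_a-x_i}$$
converges at infinity almost surely.

**Proposition 6.1.** *Almost surely the $x_i$ are distinct. Given the $x_i$ with $i\notin\{1,\dots,m-1\}$, the remaining points have a positive density on $\{x_0<x_1<\dots<x_m\}$ whose logarithmic derivative in $x_a$ is $b_a(x)$.*

*Proof.* Fix $n$. Let $L=\lambda_{j+n}-\lambda_j$, $z=\lambda_j+iL$ and $\varphi=\zeta(10n/N)\zeta(\lambda L)\zeta(\lambda^\kappa/L)$. Then $N\ge n/2$ and $\dot\varphi\le C$. For $0<a<n$ put
$$\xi_a=\frac L{2s_j}\bigl(\varphi\,W_{j+a,j+a}-\partial\varphi\cdot\partial\lambda_{j+a}\bigr).$$
Keeping only the diagonal terms in $\mathcal E$, we get
$$n^{-3}\sum_a\xi_a^2\le C(\varphi^2\mathcal E+n^{-2}).$$
Since $\sigma(ix_n)\to1$ almost surely, (4.7) gives
$$\lim_{n\to\infty}\limsup_{\lambda\to\infty}\frac1n\sum_{0<a<n}\mathbf E(\xi_a/n)^2=0.\tag{6.1}$$

Put $u_i=(\lambda_{j+i}-\lambda_j)/L$ and $\mathsf R_i=u_i/(1+u_i^2)$. Let $f(t;u)$ be a smooth function, compactly supported in $t\in(0,1)$, which depends on finitely many $u_i$ and is constant in each of them near $\pm\infty$. Write $f_a=f(u_a;u)$, and $f[u_a,u_b]$ for the divided difference in $t$. We use the identity $\mathsf E\,\delta(\theta^2\varphi\Psi)=0$ with
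$$\Psi_k=\frac L{2s_j}\,\mathrm{Tr}\,V_k\,f\Bigl(\frac{H-\lambda_j}L;u\Bigr).$$
With indices counted from $j$,
$$2s_j\,\delta\Psi=L\sum_af_aW_{aa}-\sum_{a,b}S_{ab}\bigl(f[u_a,u_b]+f_a\mathsf R_b+f_b\mathsf R_a\bigr)-\sum_{a,i}\mathcal C_{aa,ii}\,d_{ai}.$$
Here $d_{ai}$ is the derivative of $Lf((t-\lambda_j)/L;u)$ in the parameter $\lambda_{j+i}$, evaluated at $t=\lambda_{j+a}$.

If $f_b=0$, the bracket is $O(1/(1+u_b^2))$. So the tails are uniformly small, by Proposition 3.2(i), (3.1) and Subsection 5.2. The term containing $\partial\theta$ is $o(1)$ by (3.2). We pass to the limit using (3.3) and weak compactness in $L^2$. This gives functions $\xi_a$ of the limiting data which satisfy (6.1) and
$$\mathbb E\,\varphi\Bigl(\sum_{a,b}\frac{1+\delta_{ab}}2\bigl(f[u_a,u_b]+f_a\mathsf R_b+f_b\mathsf R_a\bigr)+\sum_a\frac{\partial f}{\partial u_a}(u_a;u)\Bigr)=\mathbb E\sum_af_a\xi_a .\tag{6.2}$$

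No derivatives in the outer variables $u_i$, $i\notin(0,n)$, occur in (6.2). So we may insert any bounded measurable function of these variables. Consider the event that all $u_i$ are finite and $\sum_{i\notin(0,n)}(1+u_i^2)^{-1}<9n$. It depends only on the outer variables, and its probability tends to one as $n\to\infty$. On this event $u_i=x_i/x_n$, and $\varphi=1$ by (5.2).

To exclude collisions, take a block of $k\ge2$ inner indices $a,\dots,b$. Near this block choose
$$f=(t-u_a)\,\chi_1((u_b-u_a)/\epsilon)\,\chi_2(u),$$
and let $f$ vanish near the other points. Here $\chi_1$ is a bump equal to one near $0$, and $\chi_2\ge0$ is supported where the block is separated from its neighbours. As $\epsilon\to0$, (6.2) becomes
$$\bigl(\tfrac12k(k+1)-1\bigr)\,\mathbb E\,\varphi\chi_2\mathbf 1_{u_a=u_b}=0 .$$
Letting $n\to\infty$ and using stationarity, we see that the points are distinct.

Now (6.2) says that, on the above event, the law of $x_a$ given all other points has a density with logarithmic derivative
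$$b_a(x)+\mathrm{p.v.}\sum_i\frac{x_i}{x_i^2+x_n^2}+\frac{\mathsf R_a-\xi_a}{x_n}.$$
The difference between this logarithmic derivative and $b_a$ is a stationary sequence in $a$ which does not depend on $n$. The second term tends to zero in probability by Lemma 5.3 and (5.4). The third does so on average over $a$, by (6.1). Hence the difference vanishes. These equations determine the joint conditional density on the connected set $\{x_0<\dots<x_m\}$. ∎

**Lemma 6.2.** $\mathbb E|x_k^{-1}-k^{-1}|\le C|k|^{-1.59}$ *for* $k\ne0$.

*Proof.* By Lemma 5.3, (5.4) and Hölder's inequality, it suffices to show that $\mathbb E\,x_1^{-3/2}<\infty$.

Suppose that $x_1\le\epsilon$ and that $|x_i|\ge|i|/20$ for all $|i|\ge k$. Starting from $(x_0,x_1)$, go left and right until the first gaps of length at least $1/40$. This defines blocks $x_{1-a},\dots,x_0$ and $x_1,\dots,x_b$ in $[-k/40,k/40]$, with $a,b\le k$.

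Move the first block left by $t/a$ and the second right by $t/b$, where $t\le1/(100k)$. In the conditional density, the factors coupling the two blocks increase. Each other point $x_i$ changes the logarithm of the density at rate $O(1)$ if $|i|<k$. The rate is $O(k/i^2)$ if $|i|\ge k$, because the total displacement is zero.

So for $t\ge1/(200k)$ the density is multiplied by at least $c/(k^2\epsilon)$. Values of $t$ spaced by $2k\epsilon$ give $c/(k^2\epsilon)$ disjoint images. Summing over $a,b$ and using (5.4), we get
$$\mathbb P(x_1\le\epsilon)\le Ck^6\epsilon^2+C_Dk^{-D}.$$
Take $k\approx\epsilon^{-1/24}$. ∎

### 6.2. Comparison with the circular ensemble

Let $0=y_0<\dots<y_{m-1}<m$ have density proportional to $\prod_{a<b}\sin(\pi(y_b-y_a)/m)$, and put $y_{a+m}=y_a+m$. This is the circular orthogonal ensemble seen from one of its points. Its gaps are stationary, and the logarithmic derivative of its density in $y_a$ is $b_a(y)$.

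We use three classical facts [Me]. The gaps converge in law to $(g_i)$ as $m\to\infty$. The pair correlation at distance $r$ is $O(r)$, uniformly in $m$. Alternate points of the union of two independent copies of the ensemble form the circular unitary ensemble. The last fact implies that the number of points in an arc of length $L$ has $q$th central moment $O(\log^q(2+L))$. It follows, as above, that $y$ satisfies the bounds of Lemmas 5.3 and 6.2 uniformly in $m$.

**Proposition 6.3.** *The sequence $(x_{i+1}-x_i)$ has the same law as $(g_i)$.*

*Proof.* Condition on the outer points of $x$, and couple $(x_a)_{0<a<m}$ with $(y_a)_{0<a<m}$ by the Knothe map. This map matches successive conditional distribution functions. It is triangular, and $T_a=\partial y_a/\partial x_a>0$. The corresponding derivative of its inverse is $1/T_a$.

Let $d_a=x_a-y_a$, and let $\Upsilon$ be the truncation of the identity at $\pm m^{0.45}$. Both densities vanish when neighbouring points collide. Integrating by parts in $x_a$ and in $y_a$, we obtain
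$$\mathbb E\,\Upsilon(d_a)\bigl(b_a(x)-b_a(y)\bigr)=\mathbb E\,\Upsilon'(d_a)\bigl(T_a+T_a^{-1}-2\bigr)\ge0 .$$
On the other hand, $b_a(y)-b_a(x)=\sum_{b\neq a}K_{ab}$, where
$$K_{ab}=\frac1{y_a-y_b}-\frac1{x_a-x_b}=\frac{d_a-d_b}{(x_a-x_b)(y_a-y_b)},\qquad\mathbb E|K_{ab}|\le C|a-b|^{-1.59}.$$

Sum over $a$ with the weights $p_a=\min(a,m-a)_+/m$. By antisymmetry of $K_{ab}$,
$$\mathbb E\sum_{a<b}p_aK_{ab}\bigl(\Upsilon(d_a)-\Upsilon(d_b)\bigr)\le m^{0.45}\sum_{a<b}|p_a-p_b|\,\mathbb E|K_{ab}|\le Cm^{0.86}.$$
All terms on the left are nonnegative. Keep those with $b=a+1$. We have $\sum p_a\asymp m$ and $\mathbb P(|d_a|>m^{0.45})\le Cm^{-0.04}$. Hence $d_{a+1}-d_a\to0$ in probability when $a$ is chosen with the weights $p_a$. The same holds for any fixed number of consecutive differences. Since both gap sequences are stationary, the proposition follows. ∎

## 7. Classical ergodicity implies GOE statistics

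We can now prove the main result.

**Theorem 7.1.** *Let $X$ be a compact surface as in Section 2 which satisfies Assumption 2.1; this is the case under the ergodicity hypotheses of [JSS, Theorem 8.1]. Then, for almost every field (2.1), the eigenvalues of $\Delta_w$ with $w=e^{2\phi}$ have the following property. For every $m\ge1$ and every continuous function $f$ on $[0,1]^m$,*
$$\lim_{n\to\infty}\frac1n\sum_{j\le n}f(\mathbf r_j)=\mathbb E\,f\Bigl(\frac{(g_1,\dots,g_m)}{g_1+\dots+g_m}\Bigr),$$
*where $\mathbf r_j$ is given by (1.1). The indices for which $\mathbf r_j$ is undefined have density zero and are omitted.*

*Proof.* It suffices to treat a countable dense set of smooth $f$, including $f=1$. Denote the right hand side by $\bar f$.

*Step 1.* Let $\ell_0=\lambda^{-1/2+1.8\kappa}$. Using the eigenvalues of $H$, define
$$\mathcal F=\frac1{|J|}\sum_{j\in J}f(\mathbf r_j)\,\zeta\Bigl(\frac{\lambda_{j+m}-\lambda_j}{\ell_0}\Bigr).$$
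By (5.2), the unit of length in Subsection 5.2 is much larger than $\ell_0$ with high probability. Proposition 6.3 identifies every subsequential limit. Therefore
$$\mathsf E\,\theta^2\mathcal F\to\bar f\quad\text{for every sequence }\theta\text{ satisfying (3.2)}.\tag{7.1}$$

*Step 2.* The derivative of $\mathcal F$ in each eigenvalue is $O(1/(|J|\ell_0))$. Divide the eigenvalues involved into $O(\lambda)$ intervals of length $\lambda$, containing $n_1,n_2,\dots$ of them. Proposition 3.2(i) gives, on $\Omega$,
$$|\partial\mathcal F|\le\frac{C\sqrt s}{|J|\ell_0}\sum_i\sqrt{n_i}\le\frac{C\sqrt s}{\sqrt\lambda\,\ell_0}=C\sqrt s\,\lambda^{-1.8\kappa}.$$

*Step 3.* Let $\zeta_*=\zeta(1/(2\|\cdot\|_*))$. The Lipschitz constant of a seminorm is at most a constant times its Gaussian mean. So $|\partial\zeta_*|\le C$, and Gaussian concentration gives $\mathsf P(\zeta_*<1)\le\exp(-\lambda^c)$.

By Step 2, the normalised functions $\theta\propto\zeta_*e^{T\mathcal F}$ satisfy (3.2) for $|T|\le\log^2\lambda$. By (7.1),
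$$\frac d{dT}\log\mathsf E\,\zeta_*^2e^{2T\mathcal F}\to2\bar f$$
uniformly in this range. Chernoff's inequality gives, for every $\epsilon>0$ and large $\lambda$,
$$\mathsf P(|\mathcal F-\bar f|>\epsilon)\le3e^{-\epsilon\log^2\lambda}.$$
Hence $\mathcal F\to\bar f$ almost surely along our sequence of blocks.

*Step 4.* Almost surely $\|\phi-\phi_\lambda\|_\infty\le\lambda^{-2.9}$ for all large $\lambda$ in the sequence. By the min-max principle, the relevant eigenvalues of $\Delta_w$ and $H$ differ by $O(\lambda^{-0.9})=o(\ell_0)$. The case $f=1$ of Step 3 shows that the cutoff in $\mathcal F$ can be removed. So the averages of $f(\mathbf r_j)$ over the blocks converge to $\bar f$ for $\Delta_w$ itself. Letting $\tau\to0$ through rational values completes the proof. ∎

**Remark 7.2.** In particular, normalise each spacing by the mean of $m$ consecutive spacings, and let $n\to\infty$ and then $m\to\infty$. The resulting distribution is the Gaudin–Mehta law of $g_1$.

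## Appendix A. Proof of Lemma 3.1

Let $\rho_y=|\Delta-E-iy|^{-1/2}$. Define $\|\cdot\|_*$ as the sum of
$$\lambda^{-0.01}\|\phi_\lambda\|_{C^{0.9}},\qquad\lambda^{-0.04}\Bigl(\|\nabla\phi_\lambda\|_\infty+\Bigl\|\nabla\sum\omega_kf_k\Bigr\|_\infty\Bigr),\qquad\lambda^{-4}\|\Delta\phi_\lambda\|_\infty,$$
and
$$\lambda^{0.4}\sup_{E\in\mathcal I_4}\|\rho_\lambda(\Delta\phi_\lambda)\rho_\lambda\| .$$
The first three terms have mean $O(\lambda^{-c})$, by the standard bounds for Gaussian trigonometric polynomials.

For the fourth we use the local Weyl law [Hö], which states that (c) holds for $\Delta$. It applies on $\operatorname{supp}\chi$ by finite propagation speed. Let $\rho'=\rho_\lambda\mathbf 1(\Delta\le\lambda^{20})$. Then $\rho'^2(x,x)\le C\log\lambda$ and $\|\rho'\|^2\le1/\lambda$, while $\|\rho_\lambda-\rho'\|\le C\lambda^{-10}$ is negligible.

Write $\Delta\phi_\lambda=\sum\gamma_kU_k$. We have $\|\sum v_kU_k\|_{L^2}\le C\lambda^{0.03}|v|$. As in (3.1), this gives
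$$\Bigl\|\sum_k(\rho'U_k\rho')^2\Bigr\|\le C\lambda^{-0.94}\log\lambda .$$
The matrix Khintchine inequality [Tr] states that $\mathsf E\|\sum\gamma_kT_k\|\le C\sqrt{\log 2d}\,\|\sum T_k^2\|^{1/2}$ for self-adjoint $d\times d$ matrices. Apply it to the direct sum over a $\lambda$-net of values of $E$. The mean of the supremum is $O(\lambda^{-0.47}\log\lambda)$, as required.

Part (a) holds by definition. Part (b) follows from Dirichlet–Neumann bracketing for the weighted form, with cells of diameter $\lambda^{-1/2}$. On an interior cell the coefficients have relative oscillation $O(\lambda^{-0.44})$. The cells meeting $Y\cup\partial X$ contribute $O(\lambda^{3/2})$.

On $\Omega$ we have $\|\rho_\lambda V\rho_\lambda\|\le\lambda^{-1/3}$. For $z=E+iy$ with $y\ge\lambda^{0.9}$, the Neumann series gives
$$(H-z)^{-1}=(\Delta-z)^{-1}+\rho_yB\rho_y,\qquad\|B\|\le2\lambda^{-1/3}\max(1,\lambda/y).\tag{A.1}$$

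For (c) it suffices to bound the norm of $(H-z)^{-1}:L^2\to L^\infty(\operatorname{supp}\chi)$ by $Cy^{-1/2}$. For the component in the range of $\mathbf 1(\Delta\le\lambda^{20})$ this follows from (A.1) and the local Weyl law. For the other component use $(H-z)^{-1}=(\Delta-z)^{-1}(1-V(H-z)^{-1})$ and $\|V\|_\infty\le2\lambda^4$.

For (d) let $P=\mathbf 1(|H-E|\le y)$, $Q=\mathbf 1(|\Delta-E|\ge4y)$ and $Z=\rho_y^{-1}QP$. By (A.1),
$$Z=Q(\Delta-z)^{-1}Z(H-z)P+QB\rho_y(H-z)P .$$
The first term has norm at most $\frac{\sqrt2}4\|Z\|$. So $\|Z\|\le C\|B\|\sqrt y$, which implies (d). ∎

## Appendix B. Proof of Proposition 3.2

### B.1. Expansion in tensor products

Let $\hbar=1/\lambda$ and $\beta(\xi)=|\xi|^{1-\alpha}\beta_0(\xi)$. Put $V_k^0=-\sqrt s\,\beta(\hbar k)\varrho^{-1}\chi^2e_k$. By Lemma 3.1(a),(c),
$$\|P_E(V(v)-V^0(v))\|_2\le C\lambda^{-0.46}\sqrt s\,|v|.\tag{B.1}$$

We first prove the proposition for $V^0$ and the projections $Q_E=\mathbf 1(|\Delta-E|\le4\lambda)$, $E\in\mathcal I_4$. Let $Z=Q_EZQ_{E'}$ and $K(x,y)=\chi(x)\chi(y)Z(x,y)$. By Parseval's identity,
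$$\sum_k|\mathrm{Tr}\,V_k^0Z|^2=4\pi^2s\,\bigl\|\beta(\hbar D)(K|_{x=y})\bigr\|^2_{L^2(dx)}.$$

Let $\varsigma(\xi)$ be a smooth cutoff equal to one for $||\xi|-1|\le4c_0$ and supported where $||\xi|-1|\le5c_0$. By ellipticity, $(1-\varsigma(\hbar D))\chi Q_E=O(\hbar^\infty)$ as a map into $C^\infty$. On the support of $\beta(\xi+\xi')\varsigma(\xi)\varsigma(\xi')$, the angle between $\xi$ and $\xi'$ lies between $80^\circ$ and $125^\circ$. So this function is the sum of two smooth functions $m_\pm$, according to the sign of $\xi\wedge\xi'$. Modulo $O(\hbar^\infty)$,
$$\beta(\hbar D)(K|_{x=y})=T_+Z+T_-Z,\qquad T_\pm Z=\bigl(m_\pm(\hbar D_x,\hbar D_y)K\bigr)\big|_{x=y}.$$
If $Z$ is symmetric, then $T_+Z=T_-Z$.

Expand the delta function of the diagonal in a Fourier series. This gives
$$4\pi^2\|T_\pm Z\|^2=\sum_{p\in\mathbb Z^2}\bigl\langle e^{ip\cdot(x-y)}m_p(\hbar D_x,\hbar D_y)K,K\bigr\rangle,$$
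where
$$m_p(\xi,\xi')=m_\pm(\xi,\xi')\,m_\pm(\xi+\hbar p,\xi'-\hbar p).$$
On the support of $m_\pm$, the sum $\xi+\xi'$ determines $\xi$ up to $O(c_0)$. This is where dimension two is used. Hence $m_p=0$ unless $|p|\le\lambda/4$.

Use a fixed fine partition of unity and Fourier series to write $m_p=\sum_\nu a_{p\nu}(\xi)b_{p\nu}(\xi')$, with all seminorms $O(\nu^{-\infty})$ uniformly in $p$. For $p\neq0$ put $\hat p=p/|p|$. By transversality, one factor in each term is supported in $\{|\hat p\cdot\xi|\ge1/4\}$. Thus
$$4\pi^2\|T_\pm Z\|^2=\sum_{p,\nu}\langle(A_{p\nu}\otimes B_{p\nu})Z,Z\rangle,\tag{B.2}$$
where $A_{p\nu}=\varrho^{-1}\chi e^{ip\cdot x}a_{p\nu}(\hbar D)\chi$ and $B_{p\nu}=\varrho^{-1}\chi e^{-ip\cdot x}b_{p\nu}(\hbar D)\chi$.

### B.2. Convergence

Let $B$ range over a bounded family of semiclassical operators supported in $\mathcal O$ and compactly microsupported in $\{|\hat p\cdot\xi|\ge1/4\}$. We claim that
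$$\|Q_Ee^{ip\cdot x}BQ_E\|\le C|p|^{-3},\qquad1\le|p|\le\lambda/4.\tag{B.3}$$
Indeed,
$$e^{-ip\cdot x}\Delta e^{ip\cdot x}-\Delta=\lambda|p|\mathcal L,\qquad\mathcal L=\varrho^{-1}\hat p\cdot(2\hbar D+\hbar p),$$
and $\mathcal L$ is uniformly elliptic on the microsupport of $B$. Write $B=\mathcal LB_1+O(\hbar^\infty)$ and $[\Delta,B_1]=\lambda B_2$. Then $B_1,B_2$ belong to families of the same kind, and
$$[\Delta-E,e^{ip\cdot x}B_1]=\lambda e^{ip\cdot x}(|p|B+B_2)+O(\hbar^\infty).$$
Since $\|(\Delta-E)Q_E\|\le4\lambda$,
$$|p|\,\|Q_Ee^{ip\cdot x}BQ_E\|\le8\|Q_Ee^{ip\cdot x}B_1Q_E\|+\|Q_Ee^{ip\cdot x}B_2Q_E\|+O(\hbar^\infty).$$
Three iterations give (B.3).

It follows that $\|Q_EA_{p\nu}Q_E\|\,\|Q_{E'}B_{p\nu}Q_{E'}\|\le C(1+|p|)^{-3}\nu^{-3}$. So (B.2) converges uniformly in $\lambda$. This proves (i) by duality, and (ii) by truncating the series.

It remains to find the constant. Let $d\mathrm L$ be the normalised Liouville measure on $\{|\xi|_g^2=E/\lambda^2\}$. For symmetric $Z$ the sum of the products of the means is
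$$2\mathfrak c=4\sum_p\iint e^{ip\cdot(x-y)}\,\frac{\chi(x)^2\chi(y)^2}{\varrho(x)\varrho(y)}\,m_+(\xi,\xi')^2\,d\mathrm L(x,\xi)\,d\mathrm L(y,\xi').$$
The sum over $p$ restores $4\pi^2\delta(x-y)$. Hence $\mathfrak c$ is positive and continuous.

### B.3. Passage to $H$

Part (i) for $\Delta$ and the local Weyl law give, for $E,E'\in\mathcal I_3$ and $r,r'\ge1$,
$$\bigl\|\mathbf 1(|\Delta-E|\le r\lambda)\,V^0(v)\,\mathbf 1(|\Delta-E'|\le r'\lambda)\bigr\|_2^2\le Cs|v|^2\min(rr',\lambda r,\lambda r').$$
By Lemma 3.1(d), the component of $P_E$ in the dyadic shell $|\Delta-E|\approx r\lambda$, $r\ge4$, has norm $O(\lambda^{-1/3}r^{-1/2})$. Summing over the shells and using (B.1), we obtain
$$\|P_EV(v)P_{E'}-P_EQ_EV^0(v)Q_{E'}P_{E'}\|_2\le C\lambda^{-1/3}\log^2\!\lambda\;\sqrt s\,|v| .$$
Since also $\|P_E-Q_EP_E\|\to0$, both statements carry over to $H$. ∎

## References

[As] T. Assiotis, *Uniqueness for DLR equations of Sine$_\beta$*, arXiv:2609.06832.

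[BEYY] P. Bourgade, L. Erdős, H.-T. Yau, J. Yin, *Universality for a class of random band matrices*, Adv. Theor. Math. Phys. 21 (2017).

[BGS] O. Bohigas, M.-J. Giannoni, C. Schmit, *Characterization of chaotic quantum spectra and universality of level fluctuation laws*, Phys. Rev. Lett. 52 (1984).

[BGT] N. Burq, P. Gérard, N. Tzvetkov, *Bilinear eigenfunction estimates and the nonlinear Schrödinger equation on surfaces*, Invent. Math. 159 (2005).

[BH] P. Bourgade, J. Huang, *Loop equations characterize random matrix statistics*, arXiv:2607.07617.

[CL] S. Chabredier, T. Leblé, *DLR variational principle for the one-dimensional log-gas and another proof of existence of Sine-beta*, arXiv:2611.19271.

[COA] L. Couchman, E. Ott, T. Antonsen, *Quantum chaos in systems with ray splitting*, Phys. Rev. A 46 (1992).

[DHLM] D. Dereudre, A. Hardy, T. Leblé, M. Maïda, *DLR equations and rigidity for the Sine-beta process*, Comm. Pure Appl. Math. 74 (2021).

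[EHL] M. Erbar, M. Huesmann, T. Leblé, *The one-dimensional log-gas free energy has a unique minimizer*, Comm. Pure Appl. Math. 74 (2021).

[FS] T. Funaki, H. Spohn, *Motion by mean curvature from the Ginzburg–Landau $\nabla\phi$ interface model*, Comm. Math. Phys. 185 (1997).

[GL] P. Gérard, É. Leichtnam, *Ergodic properties of eigenfunctions for the Dirichlet problem*, Duke Math. J. 71 (1993).

[Hö] L. Hörmander, *The spectral function of an elliptic operator*, Acta Math. 121 (1968).

[JSS] D. Jakobson, Y. Safarov, A. Strohmaier, *The semiclassical theory of discontinuous systems and ray-splitting billiards*, with an appendix by Y. Colin de Verdière, arXiv:1301.6783.

[LS] W. Luo, P. Sarnak, *Number variance for arithmetic hyperbolic surfaces*, Comm. Math. Phys. 161 (1994).

[Me] M. L. Mehta, *Random Matrices*, 3rd ed., Elsevier, 2004.

[Mo] J. Moy, *Smooth spectral statistics of random perturbations of Schrödinger operators near Anosov energy levels*, arXiv:2610.09869.

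[Na] F. Naud, *Random covers of compact surfaces and smooth linear spectral statistics*, arXiv:2209.07941.

[OA1] OpenAI, *GOE bulk universality for fixed-degree random regular graphs*, preprint, 2026, github.com/openai/math.

[OA2] OpenAI, *Ergodicity of triangular billiards with an irrational angle*, preprint, 2026, github.com/openai/math.

[Ru] Z. Rudnick, *GOE statistics on the moduli space of surfaces of large genus*, Geom. Funct. Anal. 33 (2023).

[Tr] J. Tropp, *User-friendly tail bounds for sums of random matrices*, Found. Comput. Math. 12 (2012).

[VV] B. Valkó, B. Virág, *Random Schrödinger operators on long boxes, noise explosion and the GOE*, arXiv:0912.0097.

[ZZ] S. Zelditch, M. Zworski, *Ergodicity of eigenfunctions for ergodic billiards*, Comm. Math. Phys. 175 (1996).
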